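\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\theoremstyle{remark}\newtheorem{rmq}[defi]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\osc}{osc}

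\title{Invariant measure and exponential mixing for the stochastic compressible Navier--Stokes equations in $1D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous gas with pressure $a\rho^\gamma$ in a closed tube, stirred by a force which is white in time. For every $\gamma\geq1$ and every viscosity, we construct an invariant measure for the Markov process of strong solutions. Under a saturation condition on the force, we prove that this measure is unique and exponentially mixing. No smallness is assumed, and one Brownian motion acting on the first Fourier mode is enough. This answers the existence question of Coti Zelati, Glatt-Holtz and Trivisa, and proves their uniqueness conjecture for all saturating forces. The estimates rest on nonlinear versions of the two almost conservation laws used by Sy for the Klein--Gordon equation.
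\end{abstract}
\paragraph{Classification:} 35Q35, 76N10, 60H15, 37A25, 37L40.
\tableofcontents

\section{Introduction}
The compressible Navier--Stokes system
\begin{equation}\label{NS}
\rho_t+(\rho u)_x=0,\qquad
d(\rho u)+(\rho u^2+a\rho^\gamma)_x\,dt=\nu u_{xx}\,dt+\rho\sum_{k\geq1}\sigma_k(x)\,d\beta_k,
\end{equation}
posed for $x\in(0,1)$ with $u=0$ at both ends, describes a randomly stirred gas in a closed tube. Here $a,\nu>0$, $\gamma\geq1$, and the $\beta_k$ are independent Brownian motions. We always assume
\begin{equation}\label{noise}
\sigma_k\in H^2\cap H^1_0,\qquad \sum_k\|\sigma_k\|_{H^2}^2<\infty .
\end{equation}
Strong solutions evolve in the space
\[
\cX=\Big\{(\rho,u)\in H^1\times H^1_0:\ \rho>0,\ \int\rho=1\Big\}.
\]
We ask whether the gas has a statistical equilibrium in $\cX$, and whether every solution converges to it.

We work with the mass coordinate $y=\int_0^x\rho$. Let $X(t,y)$ be the position of the particle $y$, let $v=X_y=1/\rho$ and $p=av^{-\gamma}$, and keep the letter $u$ for the velocity $X_t$. Then \eqref{NS} becomes
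\begin{equation}\label{Lag}
v_t=u_y,\qquad du=\Big(\nu\frac{u_y}{v}-p\Big)_ydt+\sum_k\sigma_k(X)\,d\beta_k,\qquad \int v=1 .
\end{equation}
Its energy and dissipation rate are
\[
E=\int\Big(\frac{u^2}2+e(v)\Big),\quad e(v)=a\int_1^v(1-s^{-\gamma})\,ds\geq0,\qquad D=\nu\int\frac{u_y^2}{v}.
\]
From now on, integrals without limits are over $y\in(0,1)$, and $\|\cdot\|$, $(\cdot,\cdot)$ are the norm and the inner product of $L^2$.

A state is written $U=(\ell,u)$ with $\ell=\log v$. A continuous function modulo constants has exactly one representative with $\int e^\ell=1$, and $\ell$ always denotes that representative. We can therefore use the Banach spaces
\[
\cE=(C[0,1]/\R)\times L^2,\quad \|U\|_\cE=\osc\ell+\|u\|,\qquad\quad \cH=(H^1/\R)\times L^2,
\]
where $\osc=\max-\min$. We identify $\cX$ with $(H^1/\R)\times H^1_0$, whose closed balls are compact in $\cE$. Convergence in $\cE$ implies convergence of the Eulerian fields $(\rho,u)$ in $C[0,1]\times L^2$.

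\subsection{Invariant measures for compressible fluids: Background and approaches}
\paragraph{Existence results.}
The Cauchy problem for a randomly forced one-dimensional gas was studied in \cite{TF}.Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} constructed an invariant measure for \eqref{NS} under \eqref{noise} when $\gamma=1$. Their proof needs the pressure to be linear near vacuum. They left the case $\gamma>1$ open, asked about the attracting properties of their measure, and conjectured its uniqueness.

In dimensions two and three, stationary weak martingale solutions were obtained in \cite{BFHM,BFH}. Stationary entropy solutions of the one-dimensional Euler equations with friction were constructed recently in \cite{KTT}. These works do not give uniqueness.

\paragraph{Almost conservation laws.}
Viscosity acts on the velocity only, so the energy balance gives no dissipation of the density. The same difficulty occurs for the damped and driven Klein--Gordon equation
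\[
\partial_{tt}\phi-\Delta_0\phi+\phi^3=\nu\Delta_0\partial_t\phi+\text{noise},\qquad \Delta_0=\Delta-m_0^2 .
\]
Sy \cite{Sy} treats it by adding to the energy one of the cross terms $\nu(\phi,\partial_t\phi)$, $-\nu(\Delta_0\phi,\partial_t\phi)$, together with a term of order $\nu^2$. The two resulting \emph{almost conservation laws} still vary at a rate of order $\nu$, but they dissipate the undamped variable. Written for $X$, the system \eqref{Lag} is a quasilinear wave equation with the same type of damping. This is our starting point.

\paragraph{Mixing with degenerate noise.}
For two-dimensional incompressible fluids, uniqueness with a few forced modes is due to Hairer and Mattingly \cite{HM}. Saturation conditions also appear in the control theory of Agrachev and Sarychev \cite{AS}. For bounded noises, Shirikyan \cite{Sh} and Kuksin, Nersesyan and Shirikyan \cite{KNS} derive mixing from control properties of the linearised equation. Liu, Wei, Xiang, Zhang and Zhao \cite{LWXZZ} replace smoothing by asymptotic compactness. We follow this line of ideas. In \eqref{NS}, however, the noise is unbounded and multiplicative, the density is neither forced nor smoothed, and its damping degenerates at vacuum.

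\subsection{Statement of the main result and comments}
Let $\cN$ be the closed span of the $\sigma_k$ in $H^2$, and set
\[
\cN_0=\cN\cap C^\infty[0,1],\qquad \cN_{n+1}=\cN_n+\operatorname{span}\{(\sigma\tau)':\ \sigma\in\cN_0,\ \tau\in\cN_n\}.
\]
All these functions vanish at $0$ and $1$.
\begin{defi}
The noise is \emph{saturating} if $\bigcup_n\cN_n$ is dense in $L^2(0,1)$.
\end{defi}

\begin{thm}\label{main}
Let $\gamma\geq1$, $a,\nu>0$, and assume \eqref{noise}. Then \eqref{NS} has an invariant probability measure $\mu$ on $\cX$, and $\int e^{\alpha E}d\mu<\infty$ for some $\alpha>0$. If the noise is saturating, then:
\begin{itemize}
\item $\mu$ is the only invariant probability measure on $\cX$;
\item there are $C,c>0$ and a function $V\geq1$, bounded on bounded subsets of $\cH$, such that
\begin{equation}\label{mix}
\Big|\E f(U_t)-\int f\,d\mu\Big|\leq Ce^{-ct}V(U_0)^{1/2}\big(\sup|f|+\operatorname{Lip}f\big)
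\end{equation}
for all $t\geq0$, all $U_0\in\cH$ and all bounded Lipschitz functions $f$ on $\cE$;
\item the law of $E$ under $\mu$ is absolutely continuous.
\end{itemize}
\end{thm}
The identity
\[
(\sin\pi x\,\sin n\pi x)'=\tfrac\pi2\big[(n+1)\sin(n+1)\pi x-(n-1)\sin(n-1)\pi x\big]
\]
gives the following consequence.
\begin{cor}
If $\sigma_1=b\sin\pi x$ with $b\neq0$, then all the conclusions of Theorem \ref{main} hold. The other $\sigma_k$ are arbitrary and may all vanish.
\end{cor}
\begin{rmq}
Saturation does not involve $a$, $\gamma$, $\nu$ or the size of the noise. It holds whenever $\cN=H^2\cap H^1_0$, hence for a residual set of sequences satisfying \eqref{noise}. The conjecture in \cite{CGT} is stated without a non-degeneracy hypothesis, and we do not decide it for non-saturating noises. An example is the single mode $\sin2\pi x$, which preserves the reflection symmetry of the tube.
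\end{rmq}

Let us describe the proof. The direct analogues of Sy's functionals lead to two classical quantities: the Kazhikhov--Shelukhin variable \cite{KaSh}, and the modified energy of Kanel' \cite{Ka}, which is the one used in \cite{CGT}. The dissipation of the latter degenerates at vacuum, so we modify both.

The second functional is applied to an auxiliary minorant of $\log v$, which evolves with a different pressure law. The error made by this substitution has a good sign, and we obtain exponential moments for $\int_0^t\max p\,ds$. Together with $\int_0^tD\,ds$, this quantity governs the separation of trajectories. The first functional is localised at each particle and used as a weight, which restores a uniform damping near vacuum. These two constructions are the main new estimates.

We then show that the linearised flow is the sum of a small operator and a compact one, and that shifts of the noise can almost cancel the compact part.

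We write $A\lesssim B$ for $A\leq CB$. Unless otherwise indicated, constants depend only on $a,\gamma,\nu$ and the noise. We set
\[
r=\ell_y,\qquad m=u-\nu r,\qquad p^*=\max_yp\geq a,\qquad A_0=\sum_k\|\sigma_k\|_\infty^2 .
\]
We shall use the bounds $pv\lesssim1+e(v)$ and $\|u\|^2\leq(\int|u_y|)^2\leq D/\nu$.

\section{Global wellposedness in mass coordinates}
The process $\zeta=\sum_k\sigma_k\beta_k$ has a centred Gaussian law $\bW$ on
\[
\cZ_T=\{\zeta\in C([0,T];H^2\cap H^1_0):\ \zeta(0)=0\}.
\]
We subtract the noise and use a change of unknown in the spirit of \cite{Pe}:
\begin{equation}\label{change}
\tu=u-\zeta(t,X),\qquad (h,\tu)=[\ell,\tu],\qquad\text{where }\ [\lambda,w]:=\Big(\nu\lambda-\int_0^yw,\ w\Big).
\end{equation}
The map $[\cdot,\cdot]$ is a linear isomorphism of $\cE$. In these variables \eqref{Lag} reads
\begin{equation}\label{path}
\begin{aligned}
h_t&=p+\int_0^y\zeta_x(X)u\qquad\text{(modulo constants)},\\
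\tu_t&=\nu\Big(\frac{\tu_y}v\Big)_y+\big(\nu\zeta_x(X)-p\big)_y-\zeta_x(X)u .
\end{aligned}
\end{equation}
There is no It\^o correction, since $X$ has bounded variation in time. Conversely, \eqref{path} gives $\ell_t=u_y/v$ up to a function of $t$, which vanishes because $\int v=1$.

\begin{prop}\label{wp}
For $U_0\in\cE$ and $\zeta\in\cZ_T$, the system \eqref{path} has a unique solution $U_t=\Phi_t(U_0,\zeta)$ in $C([0,T];\cE)$ with $\tu\in L^2_tH^1_0$.
\begin{enumerate}
\item The map $(U_0,\zeta)\mapsto U$ is $C^1$ from $\cE\times\cZ_T$ to $C([0,T];\cE)$.
\item If $U_0\in\cH$, then $U\in C([0,T];\cH)$ and
\begin{equation}\label{hy}
\partial_th_y=-\frac{\gamma p}{\nu}(h_y+\tu)+\zeta_x(X)u .
\end{equation}
Moreover, on $[t_0,T]$ with $t_0>0$, the function $\tu$ is bounded in $C_tH^1_0\cap L^2_tH^2\cap H^1_tL^2$ in terms of $t_0$, $T$, $\|U_0\|_\cH$ and $\|\zeta\|_{\cZ_T}$. If $U_0\in\cX$, this regularity holds up to $t=0$.
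\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: Local theory.}
The coefficient $\nu/v\in C[0,1]$ is a smooth function of $(h,\tu)\in\cE$, bounded above and below on bounded sets. The composition $(g,X)\mapsto g(X)\in L^2$ is $C^1$ when $g\in H^1$ and $X$ is a $C^1$ diffeomorphism. Hence the other terms of \eqref{path} define a $C^1$ map from $\cE\times(H^2\cap H^1_0)$ to $(C[0,1]/\R)\times H^{-1}$, Lipschitz on bounded sets.

Freeze the coefficient and these terms along an element of a ball of $C([0,\tau];\cE)$, and solve the resulting linear system. By the energy estimate, the solution map has a Lipschitz constant of order $\sqrt\tau+\|\tu_y\|_{L^2(0,\tau;L^2)}$. Comparison with a fixed $w\in H^1_0$ gives, uniformly on the ball,
\[
\|\tu_y\|_{L^2(0,\tau;L^2)}\leq C\|u_0-w\|+C\sqrt\tau\,(1+\|w_y\|).
\]
So we have a contraction for small $\tau$.

\textbf{Step 2: A priori bounds.}
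We have
\[
\frac d{dt}\int\Big(\frac{\tu^2}2+e(v)\Big)+\nu\int\frac{\tu_y^2}v=-\int\zeta_x(X)\,(\nu\tu_y+u\tu+pv).
\]
Gronwall's lemma bounds $\|\tu\|$ and $\int_0^t\!\int\tu_y^2/v$. At a maximum point of $h$ we have $\nu\ell\geq\nu\max\ell-\|\tu\|\geq-\|\tu\|$, so $p$ is bounded there. At a minimum point we use $p\geq0$. Thus the derivative of $\osc h$ is bounded from above, and $v$, $1/v$ stay bounded. The function $\tu$ is then bounded in $L^2_tH^1_0\cap H^1_tH^{-1}$. The solution therefore has a limit in $\cE$ at any finite time and can be continued.

\textbf{Step 3: Differentiability.}
Write a variation of $(h,\tu)$ as $(g,w)=[\lambda,w]$ with $\int v\lambda=0$. Set $\xi=\int_0^yv\lambda$ and $\psi=\zeta_{xx}(X)u\xi+\zeta_x(X)(w+\zeta_x(X)\xi)$. The linearised system is
\begin{equation}\label{lin}
g_t=B_1(t)(g,w),\qquad w_t=\nu(w_y/v)_y+B_2(t)(g,w),
\end{equation}
where
\[
B_1(g,w)=-\gamma p\lambda+\int_0^y\psi,\qquad B_2(g,w)=\Big(-\nu\frac{\tu_y}v\lambda+\nu\zeta_{xx}(X)\xi+\gamma p\lambda\Big)_y-\psi .
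\]
The operators $B_1(t):\cE\to C[0,1]/\R$ are uniformly bounded. The norm of $B_2(t):\cE\to H^{-1}$ is $O(1+\|\tu_y\|)$, which is square integrable in time. By contraction on short intervals, \eqref{lin} is uniquely solvable with $w\in L^2_tH^1_0\cap H^1_tH^{-1}$, for data in $\cE$ and sources in $C_t(C[0,1]/\R)\times L^2_tH^{-1}$. The implicit function theorem gives the first claim.

\textbf{Step 4: Regularity.}
The first equation of \eqref{path} is an ordinary differential equation with parameter $y$. Difference quotients give $h\in C_tH^1$ and \eqref{hy}. The equation for $\tu$ then has the form $w_t=\nu(w_y/v)_y+f$ with $f\in L^2_tL^2$. Its weak solutions have the stated regularity: multiply by $-tw_{yy}$, or by $-w_{yy}$ for data in $H^1_0$, and use $\|rw_y\|\lesssim\|r\|\,\|w_y\|^{1/2}\|w_{yy}\|^{1/2}$.
\end{proof}
The cocycle identity for $\Phi$ is clear when $\zeta$ is smooth in time, and extends by continuity. We obtain a Feller semigroup on $\cE$ which preserves $\cH$ and $\cX$. Its transition function is denoted by $P_t(U,\cdot)$.

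\section{Almost conservation laws for the viscous gas}
In this section $U_0\in\cH$. The analogues of the two functionals of \cite{Sy} are
\[
G_1=E+\nu\int(X-y)u-\nu^2\int\ell,\qquad G_2=E-\frac\nu2\int ur+\frac{\nu^2}4\|r\|^2 .
\]
Note that $G_2=\frac14\|u\|^2+\frac14\|m\|^2+\int e(v)$. Also $G_1=E-\nu\int K$, where
\[
K(y)=\nu\ell(y)-(X-1_{(y,1)},u),\qquad |K-\nu\ell|\leq\|u\|.
\]
\begin{lem}
Set $b_k(y)=(X-1_{(y,1)},\sigma_k(X))$ and $\Pi=\int(u^2+pv)$. Then $\Pi\geq a$ and
\begin{align}
dE&=\Big(-D+\frac12\sum_k\|\sigma_k(X)\|^2\Big)dt+\sum_k(u,\sigma_k(X))\,d\beta_k,\label{dE}\\
dm&=-p_y\,dt+\sum_k\sigma_k(X)\,d\beta_k,\qquad -p_y=\frac{\gamma p}\nu(u-m),\label{dm}\\
dK&=(p-\Pi)\,dt-\sum_kb_k\,d\beta_k .\label{dK}
\end{align}
In the absence of noise,
\begin{equation}\label{dG2}
\frac{dG_2}{dt}=-\frac D2-\frac{\nu\gamma}2\int pr^2 .
\end{equation}
\end{lem}
\begin{proof}
Jensen's inequality gives $\int v^{1-\gamma}\geq1$, so $\Pi\geq a$. The relation \eqref{dE} is It\^o's formula. Let $S=\nu u_y/v-p$, so that $\nu\ell_t=S+p$. Differentiating in $y$ gives \eqref{dm}. The drift of $(X-1_{(y,1)},u)$ is
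\[
\|u\|^2+S(y)-\int vS=\Pi+S(y),
\]
which gives \eqref{dK}. Finally, \eqref{dG2} follows from \eqref{dE}, \eqref{dm} and $\frac d{dt}\int e(v)=\int p_yu$.
\end{proof}

\subsection{Control of large densities}
Define
\[
\pi(s)=\begin{cases}ae^{-\gamma s},&s\leq0,\\ a(1-\gamma s),&s\geq0,\end{cases}\qquad \pi_1=(\pi-a)_+,\qquad F(s)=e\big(\exp(\min(s,0))\big).
\]
Then $\pi(s)\leq ae^{-\gamma s}$, $\pi'\leq-\gamma a$, $F\geq0$ and $F'(s)=-\pi_1(s)e^s$.

For $\omega\in H^1$ with $\omega\geq0$, we set $\hat\ell=\ell-\omega$, $\hat r=\hat\ell_y$, $\hat m=u-\nu\hat r$ and
\[
\hat G(U,\omega)=\Big(1+\frac{\gamma a}{2\nu^2}\Big)E+\frac12\|\hat m\|^2+\int e^\omega F(\hat\ell).
\]
We let $\omega$ evolve by the ordinary differential equation
\begin{equation}\label{omega}
\nu\omega_t=p-\pi(\ell-\omega).
\end{equation}
The right-hand side decreases with $\omega$ and is non-negative at $\omega=0$. So the solution is global and stays non-negative. It remains in $H^1$, since $\ell\in C_tH^1$.

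Below, $\pi,\pi',\pi_1,F$ are evaluated at $\hat\ell$. Since $\hat\ell\leq\ell$, we have $\pi\geq p$ wherever $\hat\ell\leq0$. Hence all three terms of
\[
L=D+\frac\nu2\int|\pi'|\hat r^2+\frac1\nu\int\pi_1v(\pi-p)
\]
are non-negative.

\begin{prop}\label{large}
There is a continuous local martingale $M$ such that
\begin{equation}\label{dG}
d\hat G\leq(C-L)\,dt+dM,\qquad d\langle M\rangle\leq CL\,dt .
\end{equation}
Moreover,
\begin{equation}\label{coerc}
D+p^*\lesssim1+L,\qquad \hat G\lesssim(1+L)^2 .
\end{equation}
\end{prop}
\begin{proof}
By \eqref{dm} and \eqref{omega}, we have $d\hat m=-\pi_y\,dt+\sum_k\sigma_k(X)\,d\beta_k$. Up to an It\^o term bounded by $A_0/2$, the drift of $\frac12\|\hat m\|^2$ is
\[
-\int\pi_y(u-\nu\hat r)=\int\pi_1u_y+\gamma a\int_{\{\hat\ell>0\}}\hat ru-\nu\int|\pi'|\hat r^2 .
\]
The middle term is at most $\frac\nu2\int|\pi'|\hat r^2+\frac{\gamma a}{2\nu^2}D$. Next,
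\[
\partial_t(e^\omega F)=-\pi_1u_y+(e^\omega F+\pi_1v)\,\omega_t\leq-\pi_1u_y-\frac1\nu\pi_1v(\pi-p),
\]
because $F$ vanishes unless $\hat\ell\leq0$, and there $\omega_t\leq0$. Adding the required multiple of \eqref{dE} gives the first part of \eqref{dG}. The quadratic variation grows at a rate $\lesssim\|u\|^2+\|\hat r\|^2\lesssim L$.

Let $f=\max(\pi,a)^{1/2}$. Then $p\leq f^2$ and $\|f_y\|^2\lesssim L$. On the set $\{v\geq1/2\}$ we have $p\leq2^\gamma a$, and $\int_{\{v\geq1/2\}}v\geq1/2$. The last term of $L$ is thus at least $(\min f^2-2^\gamma a)_+^2/(2\nu)$. It follows that $\max f^2\lesssim1+L$, which is the first bound in \eqref{coerc}. The second follows from $e(v)\leq av+p$ and $e^\omega F=ve^{-\hat\ell}F\lesssim vf^4$.
\end{proof}

\subsection{Control of small densities}
By \eqref{dm}, the variable $m$ is damped at the rate $\gamma p/\nu$, which is small near vacuum. By \eqref{dK}, the drift of $K$ is negative in that region. We combine the two in
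\[
H=\int m^2e^{\theta K},\qquad\text{where }\ 0<\theta\leq1/\nu,\quad 3A_0\theta\leq a .
\]
\begin{prop}\label{small}
The drift of $H$ is at most $-\frac{\theta a}2H+Cp^*(1+\|u\|^2)e^{\theta\|u\|}$.
\end{prop}
\begin{proof}
The drift of $m^2e^{\theta K}$ is $e^{\theta K}$ times
\[
\frac{2\gamma p}\nu m(u-m)+\theta(p-\Pi)m^2+\sum_k\Big(\sigma_k(X)^2-2\theta m\,\sigma_k(X)b_k+\frac{\theta^2}2m^2b_k^2\Big).
\]
We have $2m(u-m)\leq u^2-m^2$, $\theta\leq\gamma/\nu$ and $\sum_kb_k^2\leq A_0$. So this expression is at most
\[
\frac{\gamma p}\nu u^2+2A_0+\Big(\frac32A_0\theta^2-\theta a\Big)m^2 .
\]
We conclude with $e^{\theta K}\leq v^{\theta\nu}e^{\theta\|u\|}$, $\int v^{\theta\nu}\leq1$ and $pv^{\theta\nu}\leq p^*$.
\end{proof}

\section{Stationary measures and estimates}
\subsection{Step 1: Statistical controls}
We remove the auxiliary variable by setting
\[
G(U)=\inf_{\omega\in H^1,\ \omega\geq0}\hat G(U,\omega)\geq E(U),\qquad I_t=\int_0^t(D+p^*)\,ds .
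\]
\begin{prop}\label{stat}
There are $\alpha_0,\epsilon_0,c_1,c_2>0$ such that $V=e^{\alpha_0G}+\epsilon_0H$ satisfies, for $U_0\in\cH$ and $0<\alpha\leq\alpha_0$,
\begin{align}
\E\exp\big(\alpha(G(U_t)+c_1I_t)\big)&\leq\exp\big(\alpha(G(U_0)+Ct)\big),\label{expo}\\
\E V(U_t)&\leq e^{-c_2t}V(U_0)+C .\label{lyap}
\end{align}
The functions $G$ and $V$ are continuous on $\cH$. A set is bounded in $\cH$ if and only if $V$ is bounded on it.
\end{prop}
\begin{proof}
By \eqref{dG}, the drift of $e^{\alpha\hat G}$ is at most $\alpha(C-L/2)e^{\alpha\hat G}$ for small $\alpha$. So $\exp\alpha(\hat G+\frac12\int_0^tL-Ct)$ is a supermartingale. Using \eqref{coerc} and optimising the initial value of $\omega$, we get \eqref{expo}.

By \eqref{coerc}, $\hat G$ is bounded when $L$ is. The drift of $e^{\alpha_0\hat G}$ is therefore at most $C-c(1+L)e^{\alpha_0\hat G}$. The last term in Proposition \ref{small} is $\lesssim(1+L)e^{\alpha_0\hat G}$. Hence, for small $\epsilon_0$, the drift of $\hat V=e^{\alpha_0\hat G}+\epsilon_0H$ is at most $C-c_2\hat V$. Localisation and the same optimisation give \eqref{lyap}.

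Suppose $\hat G(U,\omega)\leq R$. Then $\|u\|$ and $\|\hat r\|$ are bounded. We have $\min\hat\ell\leq\min\ell\leq0$. Also $\max\hat\ell$ is bounded from below, since $\int ve^{-\hat\ell}F(\hat\ell)\leq R$ and $e^{-s}F(s)\to\infty$ as $s\to-\infty$. Thus $\hat\ell$ is bounded in $H^1$.

This has two consequences. First, for $U$ in a bounded subset of $\cH$, the infimum defining $G$ can be restricted to a bounded set of $\omega$. So $G$ is locally Lipschitz. Second, a bound on $V$ bounds $\ell$ and $K$ from below, and the bound on $H$ then controls $\|m\|$ and $\|r\|$. The converse is seen by taking $\omega=0$.
\end{proof}

The damping of density perturbations will be measured by
\[
q_{s,t}=\max_y\exp\Big(-\frac\gamma\nu\int_s^tp(t',y)\,dt'\Big)\leq1 .
\]
\begin{lem}\label{qsmall}
As $T\to\infty$, we have $q_{1,T}\to0$ in probability, uniformly for $U_0$ in bounded subsets of $\cH$.
\end{lem}
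\begin{proof}
By \eqref{dK},
\[
\min_y\int_1^Tp\,dt\geq a(T-1)-\|K(T)\|_\infty-\|K(1)\|_\infty-\Big\|\sum_k\int_1^Tb_k\,d\beta_k\Big\|_\infty .
\]
The terms in $K$ are bounded in probability by Proposition \ref{stat}. Since $\partial_yb_k=\sigma_k(X)$, the stochastic integral has second moment $O(T)$ in $H^1$.
\end{proof}

For two states $U,\bar U$, let $\lambda=\bar\ell-\ell$. This function vanishes somewhere, so $\|\lambda\|_\infty\leq\osc\lambda$. Define
\[
\varrho(U,\bar U)=1\wedge\Big(\|U-\bar U\|_\cE^2+\int pv\lambda^2\Big)^{1/2},
\]
so that
\begin{equation}\label{rho}
1\wedge\|U-\bar U\|_\cE\leq\varrho(U,\bar U)\lesssim(1+E(U))^{1/2}\|U-\bar U\|_\cE .
\end{equation}
\begin{prop}\label{stab}
Let $U_t,\bar U_t$ be solutions in $\cH$ driven by the same noise, and let $\varrho_t=\varrho(U_t,\bar U_t)$. There is $C_1$ such that, with $I_t$ computed along $U$,
\[
\E\big[\varrho_t^2e^{-C_1I_t}\big]\lesssim\varrho_0^2 .
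\]
\end{prop}
\begin{proof}
We may assume $\varrho_0<1$. Let $\tau$ be the first time when $\|\lambda\|_\infty=1$. Set
\[
z=\bar u-u,\qquad Z=\sum_k\int_0^t\big(\sigma_k(\bar X)-\sigma_k(X)\big)d\beta_k,\qquad g=\nu\lambda-\int_0^y(z-Z),
\]
and add two terms to the relative energy:
\[
N=\frac12\|z\|^2+\int\big(e(\bar v)-e(v)-e'(v)(\bar v-v)\big)+\|Z\|^2+(\osc g)^2 .
\]
Up to time $\tau$, the integrand is comparable to $pv\lambda^2$, and $\|\bar X-X\|_\infty^2\lesssim\|\lambda\|_\infty^2\lesssim N$. We also have $N_0\lesssim\varrho_0^2$ and $\varrho_t^2\lesssim N_{t\wedge\tau}$.

In the drift of the first two terms of $N$, the contributions $\pm\int(\bar p-p)z_y$ cancel. Apart from an It\^o term, what remains is at most
\[
-\nu\int\frac{z_y^2}{\bar v}-\nu\int z_y\frac{u_y}v(e^{-\lambda}-1)+C\int p\lambda^2|u_y|
\lesssim\|\lambda\|_\infty^2D+\|\lambda\|_\infty\Big(p^*D\int pv\lambda^2\Big)^{1/2}.
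\]
This is $\lesssim(D+p^*)N$. The It\^o terms of $\|z\|^2$ and $\|Z\|^2$ are $\lesssim\|\bar X-X\|_\infty^2$. Finally, $g_t=\bar p-p$ modulo constants, so the derivative of $(\osc g)^2$ is $\lesssim p^*N$. Hence $e^{-C_1I}N$, stopped at $\tau$, is a non-negative supermartingale for large $C_1$.
\end{proof}

\subsection{Step 2: Existence of a stationary measure}
Start from $U_0=0$. By \eqref{lyap}, the $U_t$ are bounded in probability in $\cH$. By Proposition \ref{wp}, the $U_{t+1}$ are then bounded in probability in $\cX$, so their laws are tight on $\cE$. The Krylov--Bogoliubov argument gives an invariant measure $\mu$. Closed balls of $\cX$ are closed in $\cE$, hence $\mu(\cX)=1$.

By invariance and \eqref{lyap},
\[
\int(V\wedge R)\,d\mu\leq\int\big((e^{-c_2t}V+C)\wedge R\big)\,d\mu .
\]
Letting $t\to\infty$ and then $R\to\infty$, we get $\int V\,d\mu\leq C$. This proves the first assertion of Theorem \ref{main}.

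\section{The linearised equation}
Fix $U_0\in\cH$ and $T>0$. Let $J_{s,t}$ be the propagator of \eqref{lin} on $\cE$. It is bounded and strongly continuous. In this section, constants other than $C_0$ may depend on $T$ and on the trajectory.

\subsection{Compactness up to a small operator}
\begin{prop}\label{compact}
For every $\zeta\in\cZ_T$, the operator $D_U\Phi_T(U_0,\zeta)$ is the sum of a compact operator and an operator of norm at most $C_0q_{0,T}$, where $C_0$ depends only on $\nu$.
\end{prop}
\begin{proof}
Consider the solutions $(g,w)$ of \eqref{lin} with data in the unit ball. By the Aubin--Lions lemma, the functions $w$ form a precompact set in $L^2_tL^2$. The difference $\delta w$ of two of them satisfies
\[
\|\delta w(T)\|^2\leq\|\delta w(t)\|^2+C\int_t^T(1+\|\tu_y\|^2)\,ds .
\]
Averaging over $t\in[T-\epsilon,T]$ shows that the $w(T)$ form a precompact set in $L^2$.

Choose the representative of $g$ which vanishes at $(t,y)=(0,0)$ and solves the first equation of \eqref{lin} exactly. We have $\nu\lambda=g+\int_0^yw-c(t)$ with $c$ bounded. Therefore
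\[
g(T)=e^{-\frac\gamma\nu\int_0^Tp}g(0)+\int_0^Te^{-\frac\gamma\nu\int_t^Tp}\Big(\int_0^y\psi-\frac{\gamma p}\nu\Big(\int_0^yw-c\Big)\Big)dt .
\]
The function $p$ is continuous, $w$ is bounded in $L^2$, and $\zeta_{xx}(X)u\in C_tL^1$ is uniformly integrable. So the second term is bounded and equicontinuous in $y$. The first term has oscillation at most $2q_{0,T}\osc g(0)$. Finally, the variation of $U$ is $(\lambda,w+\zeta_x(X)\xi)$, and the map $\lambda\mapsto\xi$ is compact.
\end{proof}

\subsection{Approximate controllability}
Let $\cC_T$ be the span of the paths $\sigma_k(x)b(t)$ with $b\in C^1$ and $b(0)=0$. It lies in the Cameron--Martin space of $\bW$.
\begin{prop}\label{dense}
If the noise is saturating, then for $\bW$-almost every $\zeta$ the space $D_\zeta\Phi_T(U_0,\zeta)\,\cC_T$ is dense in $\cE$.
\end{prop}
\begin{proof}
\textbf{Step 1: Roughness of the noise.}
For fixed $t<T$, the variables
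\[
2^{n/2}\big(\zeta(t+2^{1-n})-\zeta(t+2^{-n})\big),\qquad n\text{ large},
\]
are independent, and their common law has support $\cN$. Almost surely, every point of $\cN$ is a cluster point of this sequence. By Fubini's theorem, almost every $\zeta$ has the following property at almost every $t$:
\begin{equation}\label{rough}
\Lambda\in(H^2\cap H^1_0)^*,\quad \Lambda(\zeta(s)-\zeta(t))=O(|s-t|)\quad\Longrightarrow\quad\Lambda|_\cN=0 .
\end{equation}
This is a form of the true roughness of \cite{FS}. We fix such a path, and the rest of the proof is deterministic.

\textbf{Step 2: The annihilator.}
Replacing $\zeta$ by $\zeta+\sigma_kb$ adds the force $\sigma_k(X)b'$ to \eqref{Lag}. If we keep the path $\zeta$ in \eqref{change}, this adds the source $[0,\sigma_k(X)]b'$ to \eqref{path}. Up to an isomorphism of $\cE$, the space in the statement is thus spanned by the vectors
\[
\int_0^TJ_{t,T}[0,\sigma_k(X(t))]\,b'(t)\,dt .
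\]
Let $f\in\cE^*$ vanish on them, and set $f_t=f\circ J_{t,T}$. For every $\tau\in\cN$ we then have
\begin{equation}\label{ann}
f_t[0,\tau(X(t))]=0\qquad\text{for all }t\in[0,T].
\end{equation}
We must prove that $f=0$.

\textbf{Step 3: Regularity of $f_t$.}
Define $\eta(t)\in L^2$ by $f_t(0,w)=(\eta(t),w)$. Since \eqref{lin} is solvable for sources in $L^2_tH^{-1}$, duality gives $\eta\in L^2_tH^1_0$. Duhamel's formula, applied to a constant pair $(g,w)$ with $w\in H^1_0$, gives
\[
\frac d{dt}f_t(g,w)=\nu\Big(\frac{\eta_y}v,w_y\Big)-f_t\big(B_1(g,w),0\big)-\langle B_2(g,w),\eta\rangle .
\]
On $[t_0,T]$ with $t_0>0$, the norm $\|\tu_y\|$ is bounded. There, the last two terms are at most $C(1+\|\eta_y\|)\|(g,w)\|_\cE$ in absolute value.

Taking $g=0$, we see that $\eta_t+\nu(\eta_y/v)_y\in L^2(t_0,T;L^2)$. Step 4 of Proposition \ref{wp}, with time reversed, gives $\eta\in H^1_{loc}((0,T);L^2)$. Taking $w=0$ controls the other component of $f_t$. Thus $t\mapsto f_t$ is locally absolutely continuous on $(0,T)$ for the norm of $\cE^*$.

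\textbf{Step 4: New directions.}
Let $\tau\in C^\infty[0,1]$ vanish at the ends and satisfy \eqref{ann}. Insert the curve $[0,\tau(X)]$, for which $\lambda=\xi=0$, into \eqref{lin}. The left-hand side minus the right-hand side is
\[
\Big(-\int_0^y(u\tau'+\zeta_x\tau),\ \ u\tau'+\zeta_x\tau-\nu\tau''v\Big)=-\big[\tau',\ \nu\tau''v-\tu\tau'-(\zeta\tau)_x\big],
\]
where all functions of $x$ are evaluated at $X$. By Duhamel's formula, differentiating \eqref{ann} gives
\begin{equation}\label{bracket}
A(t):=f_t\big[\tau'(X),\ \nu\tau''(X)v-\tu\tau'(X)\big]=\Lambda_t(\zeta(t)),
\end{equation}
where $\Lambda_t(\sigma):=f_t[0,(\sigma\tau)'(X(t))]$.

Now $\tu_t$ and $v_t=u_y$ are locally in $L^2_tL^2$, and $X_t=u\in L^2_tL^\infty$. We also have
\[
\|\phi(X(s))-\phi(X(t))\|\leq C\|\phi\|_{H^1}\|X(s)-X(t)\|_\infty .
\]
With Step 3, this shows that $A$ and $t\mapsto\Lambda_t\in(H^2\cap H^1_0)^*$ are locally absolutely continuous. At almost every $t$, we obtain
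\[
\Lambda_t(\zeta(s)-\zeta(t))=A(s)-A(t)-(\Lambda_s-\Lambda_t)(\zeta(s))=O(|s-t|).
\]
By \eqref{rough} and continuity in $t$, the functional $\Lambda_t$ vanishes on $\cN$ for all $t$. In other words, $(\sigma\tau)'$ satisfies \eqref{ann} for every $\sigma\in\cN$.

\textbf{Step 5: Conclusion.}
By induction, \eqref{ann} holds on every $\cN_n$. Saturation gives $f_t[0,w]=0$ for all $w\in L^2$. Step 4 now applies to every smooth $\tau$ vanishing at the ends, and \eqref{bracket} gives $f_t[\tau'(X),0]=0$. The functions $\tau'(X)$ are dense in $C[0,1]/\R$. Hence $f_t=0$, and letting $t\to T$ gives $f=0$.
\end{proof}

\section{Uniqueness and exponential mixing}
From now on the noise is saturating. For a continuous cost $\bd\geq0$ on $\cH\times\cH$, not necessarily symmetric, let $\cW_\bd(\mu_1,\mu_2)$ be the infimum of $\int\bd$ over all couplings of $\mu_1$ and $\mu_2$. We use the convexity of this quantity \cite[Theorem 4.8]{Vi}: for a Markov kernel $P$ and any coupling $\Theta$ of $\mu_1,\mu_2$,
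\begin{equation}\label{convex}
\cW_\bd(\mu_1P,\mu_2P)\leq\int\cW_\bd\big(P(U,\cdot),P(\bar U,\cdot)\big)\,\Theta(dU,d\bar U).
\end{equation}

Let $b=C_1/(2c_1)$, and let $0<\kappa\leq1/4$ satisfy $8b\kappa\leq\alpha_0$. Define
\[
\bc(U,\bar U)=\varrho(U,\bar U)^\kappa\,e^{b\kappa G(U)}\,V(U)^{1/4}.
\]
By \eqref{rho},
\begin{equation}\label{cbound}
1\wedge\|U-\bar U\|_\cE^\kappa\leq\bc(U,\bar U)\lesssim\|U-\bar U\|_\cE^\kappa\,V(U)^{1/2}.
\end{equation}
For two solutions driven by the same noise, $\bc_t=\bc(U_t,\bar U_t)$ satisfies
\[
\bc_t^2=\big(\varrho_t^2e^{-C_1I_t}\big)^\kappa\;e^{2b\kappa(G(U_t)+c_1I_t)}\;V(U_t)^{1/2}.
\]
H\"older's inequality and Propositions \ref{stat} and \ref{stab} give
\begin{equation}\label{sync}
(\E\bc_t^2)^{1/2}\lesssim e^{C_2\kappa t}\Big(e^{-c_2t}+\frac C{V(U_0)}\Big)^{1/4}\bc_0,
\end{equation}
with $C_2$ independent of $\kappa$. The same argument without the last factor gives
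\begin{equation}\label{first}
(\E\varrho_1^{4\kappa})^{1/4}\lesssim\varrho_0^\kappa e^{b\kappa G(U_0)}=V(U_0)^{-1/4}\bc_0 .
\end{equation}
We fix $\kappa$ so small that $C_2\kappa\leq c_2/8$.

\subsection{Step 1: Shifting the noise}
\begin{lem}\label{coupling}
Let $T>1$, $R>0$ and $\epsilon\in(0,1)$. There are $\delta_*,C_*>0$ with the following property. If $U_0,\bar U_0\in\cH$, $V(U_0)\leq R$ and $\delta:=\|U_0-\bar U_0\|_\cE\leq\delta_*$, then there are random paths $\zeta,\bar\zeta\in\cZ_T$ and an event $\Gamma$ such that:
\begin{enumerate}
\item $\zeta$ has law $\bW$, and the law of $\bar\zeta$ is within $C_*\delta$ of $\bW$ in total variation;
\item $\P(\Gamma)\geq1-\epsilon$, the paths agree on $[0,1]$, and outside $\Gamma$ they agree on $[0,T]$;
\item on $\Gamma$, with $q_{1,T}$ computed along $\Phi_t(U_0,\zeta)$,
\[
\|\Phi_T(\bar U_0,\bar\zeta)-\Phi_T(U_0,\zeta)\|_\cE\leq(C_0q_{1,T}+\epsilon)\,\varrho_1 .
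\]
\end{enumerate}
\end{lem}
\begin{proof}
Use the same noise on $[0,1]$. By Proposition \ref{wp}, \eqref{rho} and \eqref{first}, there are a closed ball $\cK$ of $\cX$ and a constant $C'$, depending on $R$ and $\epsilon$, such that
\[
\P(U_1\in\cK,\ \varrho_1\leq C'\delta)\geq1-\epsilon/2 .
\]
Outside this event we take $\bar\zeta=\zeta$. On it, $Y=\bar U_1-U_1$ satisfies $\|Y\|_\cE\leq\varrho_1\leq C'\delta$, provided $C'\delta_*<1$. We condition on the noise up to time $1$ and construct the increments on the remaining interval, of length $T'=T-1$. We keep the letters $\zeta,\bar\zeta$ for these increments.

Fix $U^\circ\in\cK$, and let $\zeta^\circ$ satisfy the conclusion of Proposition \ref{dense}. Compact operators on $\cE$ are norm limits of finite-rank operators. So Propositions \ref{compact} and \ref{dense} give a bounded finite-rank operator $Q:\cE\to\cC_{T'}$ such that, at $(U^\circ,\zeta^\circ)$,
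\[
\|D_U\Phi_{T'}+D_\zeta\Phi_{T'}\,Q\|\leq C_0q_{0,T'}+\epsilon/2 .
\]
Since $\Phi_{T'}$ is $C^1$ and $q_{0,T'}$ is continuous, we get
\begin{equation}\label{local}
\|\Phi_{T'}(U+Y,\zeta+QY)-\Phi_{T'}(U,\zeta)\|_\cE\leq\big(C_0q_{0,T'}(U,\zeta)+\epsilon\big)\|Y\|_\cE
\end{equation}
for $(U,\zeta,Y)$ in a neighbourhood of $(U^\circ,\zeta^\circ,0)$.

Take a compact set of such paths $\zeta^\circ$ with measure at least $1-\epsilon/2$. A finite cover yields operators $Q_1,\dots,Q_n$ and Lipschitz functions $\chi_i\geq0$ with the following properties. We have $\sum_i\chi_i\leq1$, with equality on the compact set. The bound \eqref{local} holds with $Q_i$ on the support of $\chi_i$, for $U$ near $U^\circ$ and small $Y$.

Given $\zeta$, choose the index $i$ with probability $\chi_i(\zeta)$ and set $\bar\zeta=\zeta+Q_iY$. Let $\Gamma$ be the event that an index is chosen, and set $\bar\zeta=\zeta$ otherwise. Let $\bW_i$ be the translate of $\bW$ by $Q_iY$. By the Cameron--Martin theorem, the total variation distance from the law of $\bar\zeta$ to $\bW$ is at most
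\[
\sum_i\Big(\operatorname{Lip}(\chi_i)\|Q_iY\|_{\cZ_{T'}}+\|\bW_i-\bW\|_{TV}\Big)=O(\|Y\|_\cE).
\]
Since $\cK$ is compact in $\cE$, finitely many points $U^\circ$ suffice, and the constants are uniform.
\end{proof}

\subsection{Step 2: Contraction and recurrence}
\begin{prop}\label{contract}
There are $T>1$ and $M\geq1$ such that the cost $\bd=1\wedge(M\bc)$ satisfies
\[
\cW_\bd\big(P_T(U_0,\cdot),P_T(\bar U_0,\cdot)\big)\leq\tfrac12\bd(U_0,\bar U_0)\qquad\text{whenever }\bd(U_0,\bar U_0)<1 .
\]
\end{prop}
\begin{proof}
If $V(U_0)\geq e^{c_2T}$, we use the same noise for both solutions. By \eqref{sync}, $\E\bc_T\lesssim e^{-c_2T/8}\bc_0$, which suffices for large $T$.

If $V(U_0)\leq R:=e^{c_2T}$, then $\E V(U_T)\lesssim1$ by \eqref{lyap}. We use Lemma \ref{coupling}, and write $\bc_T$ for the cost between the two resulting states. By \eqref{cbound}, \eqref{first} and H\"older's inequality,
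\[
\E[1_\Gamma\bc_T]\lesssim\E\big[(C_0q_{1,T}+\epsilon)^\kappa\varrho_1^\kappa V(U_T)^{1/2}\big]
\lesssim\Big(V(U_0)^{-1/4}(\E q_{1,T}^{4\kappa})^{1/4}+\epsilon^\kappa\Big)\bc_0 .
\]
The constant does not depend on $T$ or $\epsilon$. The first term in the bracket tends to $0$ as $T\to\infty$, uniformly in $U_0$. Indeed, we can use $q_{1,T}\leq1$ when $V(U_0)$ is large and Lemma \ref{qsmall} otherwise. Outside $\Gamma$ the noises agree, so \eqref{sync} gives
\[
\E[1_{\Gamma^c}\bc_T]\lesssim\epsilon^{1/2}e^{C_2\kappa T}\bc_0 .
\]
We choose $T$, and then $\epsilon$, so that $\E\bc_T\leq\bc_0/4$.

The path $\bar\zeta$ can be replaced by a path of law $\bW$ which differs from it with probability at most $C_*\delta$. Since $\bd\leq1$, the optimal cost is at most $M\bc_0/4+C_*\delta$. The hypothesis and \eqref{cbound} give $\delta^\kappa\leq\bc_0<1/M$. For large $M$ this ensures both $\delta\leq\delta_*$ and $C_*\delta\leq M\bc_0/4$.
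\end{proof}

\begin{lem}\label{irred}
For each $R>0$ and each large $t$, there is $s>0$ such that
\[
\cW_\bd\big(P_t(U_0,\cdot),P_t(\bar U_0,\cdot)\big)\leq1-s\qquad\text{if }V(U_0)+V(\bar U_0)\leq R .
\]
\end{lem}
\begin{proof}
Use the same noise. With probability at least $1/2$, both $U_1$ and $\bar U_1$ lie in a fixed closed ball $\cK$ of $\cX$.

By \eqref{dG2}, the unforced solutions issued from $\cK$ stay bounded in $\cH$. Their densities are then bounded above and below, so the dissipation in \eqref{dG2} dominates a multiple of $G_2$. Hence they converge to $0$, uniformly on $\cK$.

Given $\epsilon\in(0,1)$, take $t$ so large that these solutions are within $\epsilon$ of $0$ in $\cE$ after time $t-1$. By continuity and compactness, the forced solutions issued from $\cK$ stay within $\epsilon$ of the unforced ones in $\cE$, provided the increments of $\zeta$ on $[1,t]$ are small enough. This event has positive probability.

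On this event $p$, $1/p$ and $\|u\|$ are bounded independently of $t$ and $\epsilon$. By \eqref{hy}, so is $\|U_t\|_\cH$. Then \eqref{cbound} gives $\bd(U_t,\bar U_t)\leq1/2$ for small $\epsilon$.
\end{proof}

\subsection{Step 3: Convergence to equilibrium}
\begin{proof}[Proof of \eqref{mix} and of uniqueness]
We use the argument of the weak Harris theorem of Hairer, Mattingly and Scheutzow \cite{HMS}. Let $C_V$ be the constant in \eqref{lyap}. Choose $n$ so large that $P=P_{nT}$ satisfies $PV\leq V/8+C_V$ and Lemma \ref{irred} applies with $R=16C_V$. By \eqref{convex}, Proposition \ref{contract} remains true for $P$.

For $\beta>0$, set
\[
\Sigma=V(U)+V(\bar U),\qquad \Psi=\big(\bd\,(1+\beta\Sigma)\big)^{1/2}.
\]
The Cauchy--Schwarz inequality gives
\[
\cW_\Psi\big(P(U,\cdot),P(\bar U,\cdot)\big)^2\leq\cW_\bd\big(P(U,\cdot),P(\bar U,\cdot)\big)\,\big(1+\beta\Sigma/8+2\beta C_V\big).
\]
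The right-hand side is at most $\Psi(U,\bar U)^2$ times
\[
\begin{cases}
\frac12(1+2\beta C_V)&\text{if }\bd<1,\\
(1+4\beta C_V)/(1+16\beta C_V)&\text{if }\bd=1,\ \Sigma\geq16C_V,\\
(1-s)(1+4\beta C_V)&\text{if }\bd=1,\ \Sigma\leq16C_V .
\end{cases}
\]
For small $\beta$, these three numbers are less than $1$. By \eqref{convex}, the kernel $P$ is then a strict contraction for $\cW_\Psi$.

Write $t=jnT+t'$ with $0\leq t'<nT$, and apply the contraction $j$ times to the pair $P_{t'}(U_0,\cdot)$, $\mu$. Using \eqref{lyap} and $\int V\,d\mu<\infty$, we get
\[
\cW_\Psi(P_t(U_0,\cdot),\mu)\lesssim e^{-ct}V(U_0)^{1/2}.
\]
Since $\Psi\geq1\wedge\|U-\bar U\|_\cE$, this proves \eqref{mix}. By dominated convergence, any invariant probability measure on $\cH$ agrees with $\mu$ on bounded Lipschitz functions, hence equals $\mu$.
\end{proof}

\section{Qualitative properties of the invariant measure}
\begin{prop}
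Suppose the noise is saturating. Let $f:\cE\to\R^n$ be a $C^1$ map whose derivative is onto at $\mu$-almost every point. Then the law of $f$ under $\mu$ is absolutely continuous.
\end{prop}
\begin{proof}
By invariance and Proposition \ref{dense}, for $\mu\otimes\bW$-almost every $(U,\zeta)$ the derivative of $\zeta\mapsto f(\Phi_1(U,\zeta))$ maps $\cC_1$ onto $\R^n$. By separability, it is then invertible on one of a fixed countable family of $n$-dimensional subspaces of $\cC_1$. Along each of these subspaces, $\bW$ disintegrates into non-degenerate Gaussian measures. By the inverse function theorem, the preimage of a Lebesgue null set is $\mu\otimes\bW$-null. We conclude by invariance.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Applying the proposition to a non-zero linear functional of $u$, we get $\mu(u=0)=0$. The energy is $C^1$ on $\cE$, and its derivative does not vanish where $u\neq0$. The proposition therefore applies to $f=E$.
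\end{proof}

\end{document}
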